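\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[A linear bound for Iwasawa's $\lambda$-invariant]{A bound for Iwasawa's $\lambda$-invariant that is linear in the conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R23; Secondary 11R18, 11R29.}
\keywords{Iwasawa invariants, Ferrero--Washington theorem, relative class numbers, Weyl differencing, explicit estimates.}

\begin{abstract}
For odd $p$, the $\lambda$-invariant of a Kubota--Leopoldt $p$-adic $L$-function is shown to be at most $2^{8p}f+2^{3p^2}$, where $f$ is the prime-to-$p$ part of the conductor. The best previous exponent of $f$ was $\varphi(p-1)$. The exponent $1$ is optimal if the usual conjecture on the least prime in a progression holds. For $f=1$, a bound exponential in $p$ is obtained. The method also gives Washington's theorem on non-$p$-parts of class numbers with exponents that do not depend on $p$.
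\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, and let $\omega$ be the Teichm\"uller character. Let $\chi$ be a primitive Dirichlet character whose conductor $f$ is prime to $p$, and suppose that $\theta=\chi\omega^i$ is odd. If $\theta\ne\omega^{-1}$, then the $p$-adic $L$-function $L_p(s,\theta\omega)$ is given by an Iwasawa power series $F_\theta(T)$ with integral coefficients. Ferrero and Washington~\cite{fw} proved that $F_\theta$ has nonzero reduction. We write $\lambda(\theta)$ for the order of this reduction at $T=0$. These numbers govern the growth of the $p$-part of the relative class number in the cyclotomic $\Z_p$-extension of an abelian field.

The quantitative problem raised by the Ferrero--Washington theorem is to prove an inequality
\begin{equation}\label{sought}
\lambda(\theta)\le c(p)\,f^{\kappa}
\end{equation}
with the least possible exponent $\kappa$, and with a slowly growing $c(p)$.

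Sinnott~\cite{sinnott-gamma} gave an algebraic proof of the theorem, and Rosenberg~\cite{rosenberg} extracted an explicit bound from that approach. Angl\`es~\cite[Theorem 4.5]{angles} improved it to
\begin{equation}\label{angles bound}
\lambda(\theta)<\Big(\frac{p-1}{2}\,\varphi(f)\Big)^{\varphi(p-1)}.
\end{equation}
Thus $\kappa=\varphi(p-1)$ is admissible, and we know of no smaller exponent in the literature. For $f=1$, Jin and Lee~\cite{jin-lee} recently obtained
\begin{equation}\label{jin lee bound}
\lambda(\theta)<\Big(\frac{(p-1)^2}{4\varphi(p-1)}\Big)^{\varphi(p-1)/2},
\end{equation}
with a small further gain when $p-1$ has an odd prime factor.

There is a simple obstruction to taking $\kappa$ small. As we recall in \S\ref{last section}, for every prime $r\equiv1\pmod{4p^{n+1}}$ there is a character $\theta$ with
\begin{equation}\label{lower bound}
f=4r,\qquad \lambda(\theta)\ge p^n.
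\end{equation}
So $\kappa>0$ by Linnik's theorem. If, as is conjectured, the least such $r$ is $O_{p,\varepsilon}(p^{n(1+\varepsilon)})$, then $\kappa\ge1$.

We prove that $\kappa=1$ is admissible for every odd $p$. This is Theorem~\ref{main theorem}. In terms of class numbers it reads as follows.

\begin{corollary}\label{field corollary}
Let $E$ be an imaginary abelian field of conductor $D$. The minus $\lambda$-invariant of its cyclotomic $\Z_p$-extension satisfies
\[
\lambda_p^-(E)\le \tfrac12[E:\Q]\,\big(2^{8p}D+2^{3p^2}\big).
\]
\end{corollary}

For instance, an imaginary quadratic field of discriminant $-D$ has $\lambda_p\ll_p D$, where \eqref{angles bound} gives $D^{\varphi(p-1)}$. The factor $2^{8p}$ reflects the number of terms in a difference of order $(p-3)/2$. The term $2^{3p^2}$ comes from the one norm estimate in the proof, which does not involve the conductor. Neither constant has been optimized.

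\begin{theorem}\label{main theorem}
Let $\theta=\chi\omega^i\ne\omega^{-1}$ be odd. Then
\begin{equation}\label{main bound}
\lambda(\theta)\le 2^{8p}f+2^{3p^2}.
\end{equation}
If $f=1$, then
\begin{equation}\label{p bound}
\lambda(\theta)\le 2^{9p}.
\end{equation}
\end{theorem}

The bound \eqref{main bound} improves on \eqref{angles bound} for each $p\ge5$ once $f$ is large. The logarithm of the right side of \eqref{jin lee bound} has order $\varphi(p-1)\log p\gg p\log p/\log\log p$, so \eqref{p bound} is the better bound once $p$ is large. It remains very far from the heuristic bound $\log p/\log\log p$ discussed in \cite{angles}. Also, the characters in \eqref{lower bound} have order divisible by $p$, and we do not claim that $\kappa=1$ is optimal for quadratic characters.

Our method applies equally to primes $\ell\ne p$. Washington~\cite{washington-nonp} proved that the $\ell$-part of the class number is bounded in the cyclotomic $\Z_p$-extension of an abelian field. The main step is that $\frac12B_{1,\theta\psi}$ is a unit at $\ell$ for all but finitely many characters $\psi$ of $p$-power order and $p$-power conductor. Effective results of this kind are given by Horie~\cite{horie}, Ichimura and Nakajima~\cite{ichimura-nakajima}, and Burungale and Sun~\cite{burungale-sun}. To our knowledge, the following is the first threshold whose exponents are independent of $p$.

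\begin{theorem}\label{washington theorem}
Let $\theta=\chi\omega^i$ be odd. Let $\ell$ be a prime dividing neither $2pf$ nor the order of $\chi$, and let $\mathfrak L$ be a prime of $\overline{\Q}$ above $\ell$. Let $P$ be the number of $p$-power roots of unity in the residue field of $\Q(\theta,\zeta_p)$ at $\mathfrak L$. If $\psi$ has $p$-power order and conductor
\[
q=p^{n+1}>2^{7p}fP^2+2^{3p^2}P,
\]
then $B_{1,\theta\psi}\not\equiv0\pmod{\mathfrak L}$.
\end{theorem}

In particular, let $h_n^-$ be the relative class number of $\Q(\zeta_{p^{n+1}})$. We deduce in \S\ref{last section} that every odd prime $\ell\ne p$ dividing $h_n^-/h_{n-1}^-$ satisfies
\begin{equation}\label{class number bound}
v_p(\ell^{p-1}-1)\ge \frac{n+1}{2}-p^2 .
\end{equation}

Both theorems rest on Lemmas \ref{differencing 1} and \ref{differencing 2}. As in \cite{fw,washington-nonp}, a large $\lambda$-invariant or a vanishing Bernoulli number leads to an identity
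\begin{equation}\label{model identity}
\sum_{\eta} g_\eta\Big(x_\eta+\frac{b\eta}{Q}\Big)=0\qquad(b\in\Z).
\end{equation}
Here $Q$ is a large power of $p$, $\eta$ runs over the roots of unity in $\Z_p$ up to sign, and the $g_\eta$ are step functions with values in a finite field. We difference \eqref{model identity} in the manner of Weyl, once for each $\eta\ne1$, with a step that moves the argument of $g_\eta$ only slightly. This removes those terms for most $b$. It remains to show that the term $\eta=1$ survives for many $b$.

Rosenberg and Angl\`es clear denominators in a sum of rational functions, which is an operation of the same kind. They then require all the resulting exponents to be distinct modulo $Q$. That calls for the norms of cyclotomic integers of size about $f$, and produces the exponent $\varphi(p-1)$. We count nonzero values instead. The new input is an uncertainty principle, Lemma~\ref{translates lemma}: a nonzero combination of $w$ translates of a primitive character modulo $f$, in characteristic prime to $f$, is nonzero at $\varphi(f)/w^8$ points or more.

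\section{Notation}\label{notation}

Put $K:=(p-1)/2$. Let $\mu_{p-1}$ be the group of roots of unity in $\Z_p$, and let $\eta_1=1,\eta_2,\dots,\eta_K$ represent $\mu_{p-1}/\{\pm1\}$. If $x\in\Z_p$ and $Q$ is a power of $p$, then $x/Q$ denotes the point of $\R/\Z$ determined by $x \bmod Q$. We fix an embedding of $\overline\Q$ in $\overline\Q_p$. We write $\Delta_\beta g(y):=g(y+\beta)-g(y)$, and $\supp g$ for the set where $g\ne0$. Given numbers $\beta_k$ and a set $S$ of indices, we put $\beta_S:=\sum_{k\in S}\beta_k$.

The letter $\F$ denotes an algebraic closure of a finite field of odd characteristic. Dirichlet characters with values in $\F$ are extended by zero, and their moduli are always prime to the characteristic. Such a character lifts to characteristic zero with the same conductor. So if $\chi$ is primitive modulo $f$ and $\xi\in\F$ satisfies $\xi^f=1$, the usual properties of Gauss sums give
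\begin{equation}\label{gauss}
\sum_{x\bmod f}\chi(x)\xi^x\ne0\quad\Longleftrightarrow\quad \xi\text{ has order exactly }f.
\end{equation}
A \emph{translate} of $\chi$ is a function $x\mapsto\chi(x+h)$ on $\Z/f\Z$.

A \emph{step function of level $N$} is a function $g$ on $\R/\Z$ that is constant on each interval $[j/N,(j+1)/N)$. Its \emph{jump function} is
\[
\nu(j):=g(j/N)-g((j-1)/N),\qquad j\in\Z/N\Z,
\]
and its number of jumps is $|\supp\nu|$. We call an $\F$-valued step function \emph{primitive} if $N$ is prime to the characteristic and
\begin{equation}\label{primitive}
\nu(j)=c\,\chi(j)\,\xi^j,
\end{equation}
where $c\ne0$, $N=fN'$ with $(f,N')=1$, $\chi$ is a primitive $\F$-valued character modulo $f$, and $\xi$ has order exactly $N'$.

Our step functions are built from
\[
B(y):=\{y\}-\tfrac12,\qquad \tilde B(y):=2B(y)-B(2y)=\lfloor2\{y\}\rfloor-\tfrac12 .
\]
The function $\tilde B$ has level $2$ and jump function $-(-1)^j$. For odd $r$ we have
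\begin{equation}\label{distribution}
\sum_{z\bmod r}B(y+z/r)=B(ry),\qquad \sum_{z\bmod r}\tilde B(y+z/r)=\tilde B(ry).
\end{equation}
For a Dirichlet character $\alpha$ modulo $m$ in characteristic zero, with $p\nmid m$, define
\[
G_\alpha(y):=\sum_{j\bmod m}\alpha(j)B(y+j/m),\qquad
\tilde G_\alpha(y):=\sum_{j\bmod m}\alpha(j)\tilde B(y+j/m).
\]
If $\alpha$ is not principal, then
\begin{equation}\label{G formula}
G_\alpha(y)=\sum_{j=0}^{m-1}\alpha(j)\Big(\frac jm-\Big\lfloor y+\frac jm\Big\rfloor\Big).
\end{equation}
This is a step function of level $m$ with jump function $-\alpha(-j)$, and its values are integral at all primes not dividing $m$. Finally, if $x\in\Z_p^\times$ and $q>1$ is a power of $p$, then
\begin{equation}\label{parity}
G_\alpha(-x/q)=-\alpha(-1)\,G_\alpha(x/q),
\end{equation}
and the same holds for $\tilde G_\alpha$.

\section{Preliminary lemmas}

In this section and the next, characters and step functions take values in $\F$. By the Vandermonde determinant, a sum $\sum_{k=1}^m a_k\zeta_k^z$ with distinct $\zeta_k\in\F^\times$, and with some $a_k\ne0$, cannot vanish at $m$ consecutive integers $z$.

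\begin{lemma}\label{prime power lemma}
Let $\chi$ be primitive modulo a prime power $r^a$. If $u\ne0$ is a linear combination of at most $w$ translates of $\chi$, then $|\supp u|\ge\varphi(r^a)/w^2$.
\end{lemma}

\begin{proof}
Write $u(x)=\sum_{h\in\mathcal H}c_h\chi(x+h)$ with all $c_h\ne0$. We may assume that $|\mathcal H|=w\ge2$ and, after a translation, that $0\in\mathcal H$. Put $\sigma:=|\supp u|$.

Suppose first that $a=1$. For $s\not\equiv0\pmod r$ we have
\begin{equation}\label{two ways}
\sum_{h\in\mathcal H}c_h\,u(x+sh)=\chi(s)\sum_{h\in\mathcal H}c_h\,u\big((x+h)s^{-1}\big),
\end{equation}
because both sides equal $\sum_{h,h'}c_hc_{h'}\chi(x+h+sh')$. (Double sums are used in a similar way in polynomial testing; see \cite{rubinfeld-sudan}.)

If $u(0)=0$, fix $x\in\supp u$. The left side of \eqref{two ways} equals $c_0u(x)\ne0$ for all but $(w-1)\sigma$ values of $s$. The right side vanishes for all but $w\sigma$ values of $s$. Hence $r-1\le(2w-1)\sigma\le w^2\sigma$.

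If $u(0)\ne0$, take $x=0$. For all but $2(w-1)\sigma$ values of $s$, only the terms with $h=0$ remain in \eqref{two ways}, and so $\chi(s)=1$. Since $\chi$ is not principal, $\chi(s)\ne1$ for at least $(r-1)/2$ values of $s$. Hence $r-1\le4(w-1)\sigma\le w^2\sigma$.

Now suppose that $a\ge2$. We use the simplest case of Postnikov's formula~\cite{postnikov}: since $\chi$ is primitive, there is a $\zeta\in\F$ of order $r$ with
\begin{equation}\label{postnikov}
\chi(1+zr^{a-1})=\zeta^z\qquad(z\in\Z).
\end{equation}
Let $j\le a-1$ be the largest integer such that $r^j$ divides every $h\in\mathcal H$. Inverses in exponents of $\zeta$ are taken modulo $r$.

If $j=a-1$, then for units $x$ we have $u(x)=\chi(x)U(x^{-1})$, where
\[
U(y):=\sum_{h\in\mathcal H}c_h\zeta^{yh/r^{a-1}}.
\]
The function $U$ is nonzero at $r/w$ or more residues modulo $r$. Since $u\ne0$, it is nonzero at some $y\not\equiv0$. So the number of $y\not\equiv0$ with $U(y)\ne0$ is at least $\max(1,r/w-1)\ge r/(2w)\ge(r-1)/w^2$, as required.

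If $j\le a-2$, we use induction on $w$. Split $\mathcal H$ into its $m\ge2$ classes modulo $r^{j+1}$, with representatives $h_1,\dots,h_m$, and write $u=u_1+\dots+u_m$ accordingly. If some $u_k$ is zero, we discard it and apply the induction hypothesis. Otherwise, let $u_1$ correspond to the smallest class. Then $|\supp u_1|\ge\varphi(r^a)m^2/w^2$ by induction.

Fix $x\in\supp u_1$, and put $t=zr^{a-1-j}$ with $z\in\Z$. If $j=0$, then \eqref{postnikov} gives
\[
u(x+t)=\sum_{k:\ r\nmid x+h_k}u_k(x)\,\zeta^{z(x+h_k)^{-1}}.
\]
If $j\ge1$, then $x$ is a unit, $r$ divides both $t$ and $h$, and $r^{a-1}\mid ht$ for $h\in\mathcal H$. Therefore
\[
\frac{x(x+h+t)}{(x+h)(x+t)}\equiv1-\frac{ht}{x^2}\pmod{r^a},
\]
and \eqref{postnikov} gives
\[
u(x+t)=\frac{\chi(x+t)}{\chi(x)}\sum_{k=1}^m u_k(x)\,\zeta^{-z(h_k/r^j)x^{-2}}.
\]
In both cases the sum has at most $m$ distinct frequencies and a nonzero coefficient. So $u(x+t)\ne0$ for some $0\le z<m$. It follows that $\sigma\ge|\supp u_1|/m\ge\varphi(r^a)/w^2$.
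\end{proof}

\begin{lemma}\label{translates lemma}
Let $\chi$ be primitive modulo $f$. If $u\ne0$ is a linear combination of at most $w$ translates of $\chi$, then $|\supp u|\ge\varphi(f)/w^8$.
\end{lemma}

\begin{proof}
We use induction on the number of prime factors of $f$, the case $f=1$ being trivial. Write $f=f_1r^a$ with $r\nmid f_1$, and $\chi=\chi_1\chi_2$ accordingly. By the Chinese remainder theorem,
\begin{equation}\label{representation}
u(x_1,x_2)=\sum_{h\bmod r^a}u_h(x_1)\,\chi_2(x_2+h),
\end{equation}
where $u_h$ is a combination of $w_h$ translates of $\chi_1$ and $\sum_h w_h\le w$. Choose such a representation with $\sum_h w_h$ minimal and, subject to this, with the number $m$ of nonzero $u_h$ minimal. Then $w_h=0$ if and only if $u_h=0$.

Call a coset of $r^{a-1}\Z/r^a\Z$ a block. By \eqref{gauss} and Fourier inversion,
\begin{equation}\label{kernel}
\sum_h c_h\chi_2(\cdot+h)=0\quad\Longleftrightarrow\quad h\mapsto c_h\text{ is constant on every block}.
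\end{equation}
We claim that some block contains elements $h,h'$ with
\begin{equation}\label{light pair}
u_h\ne u_{h'},\qquad w_h+w_{h'}\le wm^{-1/4}.
\end{equation}

Choose a block $C$ that has nonzero weights $w_h$, and on which the mean of these weights is at most $w/m$. Let $h\in C$ have the least nonzero weight, so that $w_h\le w/m$. If $u_{h'}=0$ for some $h'\in C$, then \eqref{light pair} holds.

Otherwise, let $e\ge1$ be the number of $h'\in C$ with $u_{h'}=u_h$. Subtract $u_h$ from $u_{h'}$ for every $h'\in C$. By \eqref{kernel}, this does not change $u$. It lowers $m$, and it changes the total weight by at most $(r-e)w_h-ew_h$. Minimality forces $r-e>e$. Thus more than $r/2$, and at least two, of the elements $h'\in C$ have $u_{h'}\ne u_h$. Take the one of least weight. Then $w_{h'}\le2w/m$. Also $w_h+w_{h'}\le2w/3$, since a third element of $C$ has weight at least $w_{h'}\ge w_h$. We have $\min(3/m,2/3)\le m^{-1/4}$, as one checks separately for $m\le5$ and $m\ge5$. This proves \eqref{light pair}.

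By induction, $u_h(x_1)\ne u_{h'}(x_1)$ for at least $\varphi(f_1)m^2/w^8$ values of $x_1$. For each of them, \eqref{representation} and \eqref{kernel} show that $u(x_1,\cdot)$ is a nonzero combination of at most $m$ translates of $\chi_2$. By Lemma~\ref{prime power lemma}, its support has at least $\varphi(r^a)/m^2$ elements. Multiplying the two counts gives the result.
\end{proof}

\begin{lemma}\label{jump lemma}
Let $\nu$ be the jump function of a primitive step function of level $N$ with $J$ jumps. If $s\ge0$ and $v_1,\dots,v_s\not\equiv0\pmod N$, then
\[
|\supp\Delta_{v_1}\cdots\Delta_{v_s}\nu|\ge2^{-8s}J.
\]
\end{lemma}

\begin{proof}
Use the notation of \eqref{primitive}, so that $J=\varphi(f)N'$. Let $\xi_1\in\F$ have order $f$. Then $\Omega:=\xi_1\xi^{-1}$ has order $N$, and $\sum_{j\bmod N}\nu(j)\Omega^j\ne0$ by \eqref{gauss}. Applying $\Delta_v$ multiplies this sum by $\Omega^{-v}-1$. So $\Delta_{v_1}\cdots\Delta_{v_s}\nu$ is not zero. It equals $\xi^j$ times a combination of at most $2^s$ translates of $\chi$, and Lemma~\ref{translates lemma} applies.
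\end{proof}

The last lemma of this section is needed only for \eqref{p bound}. Given a power $Q$ of $p$, define the height of $\eta\in\mu_{p-1}$ by
\[
H(\eta):=\min\{\max(|u|,|v|):\ (u,v)\in\Z^2\setminus\{0\},\ u\eta\equiv v\ (\mathrm{mod}\ Q)\}.
\]
Note that $H(-\eta)=H(\eta)$ and $H(1)=1$. Part (a) below is proved by forming products of rationals of small height. Geng and Zhai use the same device for Teichm\"uller representatives; see the account in \cite[\S4.2]{pasol-turcas}.

\begin{lemma}\label{height lemma}
Suppose that $Q>2^{16K+1}$.
\begin{enumerate}
\item[(a)] For each integer $s\ge1$, at most $s$ classes in $\mu_{p-1}/\{\pm1\}$ have height at most $16^s$.
\item[(b)] Let $\eta\in\mu_{p-1}$, let $2M^2\le Q$, and let $I$ be a set of $M$ consecutive residues modulo $Q$. Then $m\eta\in I$ for at most $M/H(\eta)+1$ integers $1\le m\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $s<K$. Put $X=16^s$ and $t=\lceil K/s\rceil$. Then $st<2K$, and so $2X^{2t}<Q$. Suppose that $n$ classes have height at most $X$. For each of them choose a representative $\eta$ and a pair $(u,v)$ attaining $H(\eta)$. Both $u$ and $v$ are nonzero, and we attach to the class the ratio $|v/u|$.

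These $n$ ratios are distinct. Indeed, $u'v=\pm uv'$ implies $Q\mid uu'(\eta\mp\eta')$. For distinct classes this is impossible, since $\eta\mp\eta'$ is a $p$-adic unit and $0<|uu'|<Q$.

If two products of $t$ of the $\eta$ agree up to sign, then $\prod v\prod u'\equiv\pm\prod v'\prod u\pmod Q$. As $2X^{2t}<Q$, this is an equality, and the corresponding products of ratios agree. So the $t$-fold products of the ratios take at most $K$ values. But $n$ distinct positive numbers have at least $t(n-1)+1$ distinct $t$-fold products. Hence $n-1<K/t\le s$.

(b) Represent $I$ by consecutive integers. Each solution gives a point $(m,y)\in\Z^2$ with $y\in I$ and $m\eta\equiv y$. The difference $(u,v)$ of two such points satisfies $u\eta\equiv v$ and $|u|,|v|<M$. The determinant of two differences is divisible by $Q$ and has absolute value less than $2M^2$, so it is zero. The points therefore lie on a line. In the maximum norm they are $H(\eta)$-spaced and have diameter less than $M$, which gives the bound.
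\end{proof}

\section{Differencing lemmas for step functions}

Let $Q$ be a power of $p$, let $g_1,\dots,g_K$ be step functions of level $N$, and let $x_1,\dots,x_K\in\R/\Z$. Throughout this section we put $\phi_k(b):=g_k(x_k+b\eta_k/Q)$ and assume that
\begin{equation}\label{identity}
\phi_1(b)+\dots+\phi_K(b)=0\qquad\text{for all }b\in\Z.
\end{equation}
We fix integers $e_k$ with $e_k\eta_k\equiv1\pmod Q$.

\begin{lemma}\label{differencing 1}
Suppose that $g_1$ is primitive, and that no $g_k$ has more jumps than $g_1$. Then
\[
Q\le\max\big(2^{14K}N,\ 2^{11K^2}\big).
\]
\end{lemma}

\begin{proof}
Let $J$ be the number of jumps of $g_1$. Put $Y:=2^{11K}$ and $\delta:=Y/Q$, and suppose that the conclusion fails. Since $8K^2\le2^{3K}$, we then have
\begin{equation}\label{size assumptions}
\delta\le\frac1{8K^2N},\qquad Q>Y^K.
\end{equation}

We first choose the steps. We claim that for each $2\le k\le K$ there are integers $m_k,v_k$ with $0<|m_k|\le4K^2$ such that
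\begin{equation}\label{steps}
\beta_k:=\frac{m_ke_k}{Q}=\frac{v_k}{N}+\epsilon_k,\qquad0\le\epsilon_k\le\frac1{2KN},
\end{equation}
and such that one of the following holds:
\begin{enumerate}
\item[(I)] $\epsilon_k\ge2\delta$;
\item[(II)] $\epsilon_k\le\delta/K$ and $v_k\not\equiv0\pmod N$.
\end{enumerate}
Dirichlet's approximation theorem, applied to $Ne_k/Q$, gives \eqref{steps} with $0<|m_k|\le2K$, after a change of sign if necessary. If $\epsilon_k\ge2\delta$, then (I) holds. If $\delta/K<\epsilon_k<2\delta$, multiply $m_k$, $v_k$ and $\epsilon_k$ by $2K$. Then (I) holds, and \eqref{steps} is preserved because $4K\delta\le1/(2KN)$.

It remains to rule out the case where $\epsilon_k\le\delta/K$ and $N\mid v_k$. In that case $s:=Q\epsilon_k$ is an integer with $0\le s\le Y/K$, and $m_k\equiv s\eta_k\pmod Q$. Let $d\ge3$ be the order of $\eta_k$, and let $\Phi_d$ be the homogeneous cyclotomic polynomial. The integer $\Phi_d(m_k,s)$ is nonzero, and it is divisible in $\Z_p$ by $m_k-s\eta_k$. Since $K\ge2$ and $\varphi(d)\le K$, we obtain
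\[
Q\le|\Phi_d(m_k,s)|\le(2K+Y/K)^{\varphi(d)}\le Y^K,
\]
contrary to \eqref{size assumptions}. This proves the claim.

Now define
\[
\Psi:=\Delta_{\beta_2}\cdots\Delta_{\beta_K}g_1,
\]
and let $Z$ be the number of points $y=x_1+b/Q$ of $\R/\Z$, with $b\in\Z$, at which $\Psi(y)\ne0$. We bound $Z$ from above and from below.

For the upper bound, apply $\Delta_{m_2e_2}\cdots\Delta_{m_Ke_K}$ to \eqref{identity}. The first term becomes $\Psi(x_1+b/Q)$. Let $k\ge2$. Adding $m_ke_k$ to $b$ moves the argument of $g_k$ by $m_k/Q$. A given jump of $g_k$ is crossed in this way for at most $|m_k|$ residues $b$ modulo $Q$. So $\Delta_{m_ke_k}\phi_k$ is supported on at most $4K^2J$ residues. Each of the other $K-2$ differences at most doubles the size of the support. Therefore
\begin{equation}\label{Z upper}
Z\le(K-1)\,2^{K-2}\cdot4K^2J<K^32^KJ\le2^{3K}J.
\end{equation}

For the lower bound, let $\mathcal T$ be the set of indices of type (II). Fix an integer $j$ and a point $y\in[j/N-2\delta,\,j/N-\delta)$. We compare $\Psi(y+2\delta)$ with $\Psi(y)$, using
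\[
\Psi(y)=\sum_{S\subseteq\{2,\dots,K\}}(-1)^{K-1-|S|}\,g_1\Big(y+\frac{v_S}{N}+\epsilon_S\Big).
\]
We have $0\le\epsilon_S\le1/(2N)$ and $\delta\le1/(8N)$. So for every $S$, the point $y+2\delta+\epsilon_S$ lies in $[j/N,(j+1)/N)$. If $S$ contains an index of type (I), then $y+\epsilon_S$ lies in the same interval. If $S\subseteq\mathcal T$, then $\epsilon_S\le\delta$, and $y+\epsilon_S$ lies in $[(j-1)/N,j/N)$. Writing $\nu$ for the jump function of $g_1$, we conclude that
\begin{equation}\label{jump of Psi}
\Psi(y+2\delta)-\Psi(y)=\sum_{S\subseteq\mathcal T}(-1)^{K-1-|S|}\nu(j+v_S)
=\pm\Big(\prod_{k\in\mathcal T}\Delta_{v_k}\Big)\nu(j).
\end{equation}

By Lemma~\ref{jump lemma}, the right side of \eqref{jump of Psi} is nonzero for at least $2^{-8K}J$ residues $j$ modulo $N$. For each such $j$, the interval $[j/N-2\delta,\,j/N-\delta)$ contains exactly $Y$ points $y$ of the form $x_1+b/Q$. The points $y+2\delta$ are also of this form, and $\Psi$ is nonzero on at least one member of each pair $\{y,y+2\delta\}$. All these pairs are disjoint in $\R/\Z$, because $3\delta\le1/N$. Hence $Z\ge2^{-8K}JY=2^{3K}J$, which contradicts \eqref{Z upper}.
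\end{proof}

When there are only two jumps, we can dispense with the norm estimate by choosing the steps at random.

\begin{lemma}\label{differencing 2}
Suppose that $N=2$ and that $g_1$ is not constant. Then $Q\le2^{16K+1}$.
\end{lemma}

\begin{proof}
Suppose that $Q>2^{16K+1}$, and put $M:=16^K$, so that $2M^2<Q$. Choose $m_1,\dots,m_K$ independently and uniformly from $\{1,\dots,M\}$. Fix an integer $z$ with $x_1+z/Q\in[0,1/Q)$ modulo $1$, and put
\[
b:=z-m_1,\qquad b_1:=M,\qquad b_k:=m_ke_k\quad(2\le k\le K).
\]
Applying $\Delta_{b_1}\cdots\Delta_{b_K}$ to \eqref{identity} gives
\begin{equation}\label{cube}
\sum_{j=1}^K\ \sum_{S\subseteq\{1,\dots,K\}\setminus\{j\}}(-1)^{|S|}\,\Delta_{b_j}\phi_j(b+b_S)=0.
\end{equation}
The term with $(j,S)=(1,\emptyset)$ is always nonzero, since $x_1+b/Q\in[-M/Q,0)$ and $x_1+(b+M)/Q\in[0,M/Q)$. We obtain a contradiction by showing that, with positive probability, all the other terms vanish.

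Let $(j,S)\ne(1,\emptyset)$. Then $S^*:=(S\cup\{1\})\setminus\{j\}$ is not empty, and we define
\[
H(j,S):=\max_{k\in S^*}H(\eta_j/\eta_k).
\]
The step $b_j$ moves the argument of $g_j$ forward by at most $M/Q$. So if the term $(j,S)$ is nonzero, then $(b+b_S)\eta_j$ lies in one of two sets of $M$ consecutive residues modulo $Q$, which depend only on $j$. For $k\in S^*$, the coefficient of $m_k$ in $(b+b_S)\eta_j$ is $\pm\eta_j/\eta_k$ modulo $Q$. Fix all the other variables and apply Lemma~\ref{height lemma}(b). This shows that the term $(j,S)$ is nonzero with probability at most $2/H(j,S)+2/M$.

Next we count pairs using Lemma~\ref{height lemma}(a). Only the trivial class has height at most $16$, so $H(j,S)>16$. Suppose that $H(j,S)\le16^s$. Then $H(\eta_j)\le16^s$, since either $j=1$ or $1\in S^*$. This leaves at most $s$ choices for $j$. Given $j$, at most $s-1$ indices $k\ne j$ have $H(\eta_j/\eta_k)\le16^s$, so there are at most $2^{s-1}$ choices for $S$. There are fewer than $K2^{K-1}$ pairs in all. Hence the probability that some term of \eqref{cube} other than $(1,\emptyset)$ is nonzero is at most
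\[
\frac{K2^K}{M}+2\sum_{s\ge2}\frac{s\,2^{s-1}}{16^{s-1}}\le\frac18+\frac{30}{49}<1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main theorem}}\label{main proof}

Let $\mathcal O$ be the ring of integers of $\Q_p(\chi)$, let $\pi$ be a uniformizer, and let $\F$ be an algebraic closure of $\mathcal O/\pi$. For $F\in\mathcal O[[T]]$, let $\ord F\le\infty$ be the order at $T=0$ of $F\bmod\pi$. Thus $\lambda(\theta)=\ord F_\theta$.

Write $\chi$ as the product of a character of $p$-power order and a character of order prime to $p$. Let $\chi'$ be the primitive character inducing the second factor, and let $f'$ be its conductor. For a prime $r\ne p$, a character of $p$-power order is trivial on $1+r\Z_r$. It follows that $f/f'$ is a product of distinct primes $r\equiv1\pmod p$, none of which divides $f'$. Reduction modulo $\pi$ is injective on the values of $\chi'$, so the reduction of $\chi'$ is primitive modulo $f'$.

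In this section, $\alpha$ denotes either $\chi$ or a character induced by $\chi'$ to a modulus dividing $f$. We put $G_\alpha^*:=G_\alpha$ if $f'>1$, and $G_\alpha^*:=\tilde G_\alpha$ if $f'=1$. By \eqref{G formula} in the first case, and by definition in the second, $G_\alpha^*$ takes values in $\mathcal O$, and its reduction depends only on the modulus and the reduction of $\alpha$.

\subsection{Stickelberger elements}
For $n\ge0$, put $q=p^{n+1}$ and $\Gamma_n:=(\Z/q\Z)^\times/\mu_{p-1}$. Write $[x]$ for the class of $x$ in $\Gamma_n$, or in the inverse limit of these groups. Identify $\varprojlim\mathcal O[\Gamma_n]$ with $\mathcal O[[T]]$ by $[1+pf]=1+T$. Then
\begin{equation}\label{finite level}
\ord F\ge p^n\quad\Longleftrightarrow\quad\text{the image of $F$ in }(\mathcal O/\pi)[\Gamma_n]\text{ is zero}.
\end{equation}
By Iwasawa's construction \cite[\S7.2, Theorem 7.10]{washington-book}, for $\theta\ne\omega^{-1}$ the elements
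\[
\mathfrak s_n:=-\sum_{b\in(\Z/fq\Z)^\times}\theta(b)\,B\Big(\frac b{fq}\Big)[b]^{-1}
\]
lie in $\mathcal O[\Gamma_n]$, and they are the images of $F_\theta$. (The constant $-\frac12$ in $B$ contributes nothing, as $\theta$ is odd.) Substituting $b=fx+qj$ gives
\begin{equation}\label{stickelberger}
\mathfrak s_n=-\omega^i(f)[f]^{-1}\,\chi(q)\sum_{x\in(\Z/q\Z)^\times}\omega^i(x)\,G_\chi(x/q)\,[x]^{-1}.
\end{equation}

Define
\[
A_n(\alpha):=\alpha(q)\sum_{x\in(\Z/q\Z)^\times}\omega^i(x)\,G_\alpha^*(x/q)\,[x]^{-1}\in\mathcal O[\Gamma_n].
\]
By \eqref{distribution}, we have $\sum_{z\bmod p}G_\alpha^*(y+z/p)=\alpha(p)^{-1}G_\alpha^*(py)$. So the $A_n(\alpha)$ are compatible, and they define a series $A(\alpha)\in\mathcal O[[T]]$.

If $f'>1$, then \eqref{stickelberger} shows that $A(\chi)$ is a unit times $F_\theta$. If $f'=1$, then $f$ is odd and $\tilde G_\chi(y)=2G_\chi(y)-\chi(2)^{-1}G_\chi(2y)$. So $A(\chi)$ is a unit times $(2-\theta(2)^{-1}[2])F_\theta$. In either case,
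\begin{equation}\label{first reduction}
\lambda(\theta)\le\ord A(\chi).
\end{equation}

\subsection{Passing from $\chi$ to $\chi'$}
This step is the standard congruence behind Kida's formula; compare \cite{sinnott-rh}. Let $\alpha$ have modulus $m$, let $r\nmid m$ be a prime dividing $f/f'$, and let $\alpha_r$ be the character modulo $mr$ induced by $\alpha$. By \eqref{distribution},
\[
G_{\alpha_r}^*(y)=G_\alpha^*(ry)-\alpha(r)G_\alpha^*(y).
\]
Since $\omega(r)=1$, this gives $A(\alpha_r)=([r]-\alpha(r))A(\alpha)$. Now $\chi$ is congruent modulo $\pi$ to the character modulo $f$ induced by $\chi'$. Therefore
\begin{equation}\label{kida}
A(\chi)\equiv A(\chi')\prod_{r\mid f/f'}\big([r]-\chi'(r)\big)\pmod\pi.
\end{equation}
We have $[r]=(1+T)^s$ with $v_p(s)=v_p(r-1)-1$. So the factor at $r$ has order $0$ or $p^{v_p(s)}$, which is at most $r-1$. Summing over $r$ and using \eqref{first reduction}, we obtain
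\begin{equation}\label{second reduction}
\lambda(\theta)\le\ord A(\chi')+f-1.
\end{equation}

\subsection{Conclusion}
Suppose that $p^n\le\ord A(\chi')$. Then $A_n(\chi')\equiv0\pmod\pi$ by \eqref{finite level}. Taking the coefficient of $[1+pb]^{-1}$, we find that
\[
\sum_{\eta\in\mu_{p-1}}\eta^i\,G_{\chi'}^*\Big(\frac{(1+pb)\eta}{q}\Big)\equiv0\pmod\pi\qquad(b\in\Z).
\]
Since $\chi'(-1)(-1)^i=-1$, formula \eqref{parity} shows that the terms for $\eta$ and $-\eta$ are equal. Thus \eqref{identity} holds with
\[
Q=p^n,\qquad x_k=\eta_k/q,\qquad g_k=\eta_k^i\,G_{\chi'}^*\bmod\pi.
\]
By \S\ref{notation}, these step functions are primitive, and they all have the same number of jumps. Their level is $N=f'$ if $f'>1$, and $N=2$ if $f'=1$. In particular $N\le2f$.

Lemma~\ref{differencing 1} now bounds every power $p^n$ that is at most $\ord A(\chi')$. Hence
\[
\ord A(\chi')<p\max\big(2^{14K+1}f,\ 2^{11K^2}\big).
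\]
Since $p\,2^{14K+1}+1\le2^{8p}$ and $p\,2^{11K^2}\le2^{3p^2}$, the bound \eqref{main bound} follows from \eqref{second reduction}. If $f=1$, we use Lemma~\ref{differencing 2} instead, and obtain $\lambda(\theta)<p\,2^{16K+1}\le2^{9p}$. This proves \eqref{p bound}.\qed

\section{Proof of Theorem~\ref{washington theorem}}

Suppose that $B_{1,\theta\psi}\equiv0\pmod{\mathfrak L}$. Let $\F$ be the residue field of $\mathfrak L$, and let $\F_0\subset\F$ be the residue field of $\Q(\theta,\zeta_p)$. Put $G:=G_\chi$ and $N_0:=f$ if $f>1$, and put $G:=\tilde B$ and $N_0:=2$ if $f=1$. By our assumptions on $\ell$, the reduction of $G$ is a primitive step function of level $N_0$ with values in $\F_0$. Let $\nu_0$ be its jump function.

The substitution used in \eqref{stickelberger} gives
\[
B_{1,\theta\psi}=\chi(q)\,\omega^i\psi(f)\sum_{x\in(\Z/q\Z)^\times}\omega^i\psi(x)\,G_\chi(x/q).
\]
When $f=1$, replacing $G_\chi=B$ by $\tilde B$ multiplies the sum by $2-\omega^i\psi(2)^{-1}$. So in all cases, working in $\F$ from now on, we have
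\begin{equation}\label{vanishing sum}
\sum_{x\in(\Z/q\Z)^\times}\omega^i(x)\psi(x)\,G(x/q)=0.
\end{equation}

Following Washington~\cite{washington-nonp}, we apply the Frobenius automorphism over $\F_0$. It fixes the values of $\omega^i$ and $G$. Since $P\ge p$ is the exact power of $p$ dividing $|\F_0|-1$, the powers of $|\F_0|$ are dense in $1+P\Z_p$. Thus \eqref{vanishing sum} remains true with $\psi^{1+Pt}$ in place of $\psi$, for every integer $t$.

Put $Q:=q/P$. The hypothesis on $q$ implies that $P\mid Q$. The kernel of $\psi^P$ in $(\Z/q\Z)^\times$ is $\mu_{p-1}\cdot(1+Q\Z)$, and its index is prime to $\ell$. By orthogonality, the part of the sum \eqref{vanishing sum} over each coset of this kernel is zero.

Because $q\mid Q^2$, we have $\psi(1+Qz)=\zeta^z$ for all $z$, where $\zeta$ has order exactly $P$. The coset of $1+Pb$ consists of the elements $x=(1+Pb)\eta(1+Qz)$, with $\eta\in\mu_{p-1}$ and $z\bmod P$. For such $x$,
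\[
\frac xq\equiv\frac\eta q+\frac{b\eta}Q+\frac{\eta z}P\pmod1,\qquad
\omega^i(x)\psi(x)=\psi(1+Pb)\,\omega^i(\eta)\,\zeta^z.
\]
The terms for $x$ and $-x$ are equal by \eqref{parity}. Hence \eqref{identity} holds with $x_k=\eta_k/q$ and
\[
g_k(y):=\omega^i(\eta_k)\sum_{z\bmod P}\zeta^z\,G\Big(y+\frac{\eta_kz}{P}\Big).
\]

Each $g_k$ has level $N=N_0P\le2fP$. At the point $j/N$, only the term with $j+N_0\eta_kz\equiv0\pmod P$ can jump. So the jump function of $g_k$ is
\[
j\longmapsto\omega^i(\eta_k)\,\nu_0(jP^{-1})\,\zeta^{-j(N_0\eta_k)^{-1}},
\]
where the inverses are taken modulo $N_0$ and $P$ respectively. Thus the $g_k$ are primitive, and they all have the same number of jumps. Lemma~\ref{differencing 1} gives
\[
q/P\le\max\big(2^{14K+1}fP,\ 2^{11K^2}\big)\le2^{7p}fP+2^{3p^2},
\]
contrary to the hypothesis on $q$.\qed

\section{Proofs of Corollary~\ref{field corollary} and of the bounds \eqref{lower bound} and \eqref{class number bound}}\label{last section}

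\begin{proof}[Proof of Corollary~\ref{field corollary}]
Every character of $E$ is uniquely a product $\theta\psi$, where $p^2$ does not divide the conductor of $\theta$, and $\psi$ has $p$-power order and $p$-power conductor. The characters $\theta$ that occur belong to an imaginary abelian field $E'$ with $[E':\Q]\le[E:\Q]$. The cyclotomic $\Z_p$-extensions of $E$ and $E'$ have the same union, so $\lambda_p^-(E)=\lambda_p^-(E')$. By the analytic class number formula, as in \cite[\S7.3]{washington-book}, $\lambda_p^-(E')$ is the sum of $\lambda(\theta)$ over the odd characters $\theta\ne\omega^{-1}$ of $E'$. There are at most $\frac12[E:\Q]$ of them, and each has $f\le D$. Now apply \eqref{main bound}.
\end{proof}

\begin{proof}[Proof of bound \eqref{lower bound}]
Let $\chi'$ be the odd character modulo $4$, and let $\theta=\chi$ be the product of $\chi'$ and a character of order $p$ modulo $r$. Then $f=4r$ and $f'=4$, so $\lambda(\theta)=\ord A(\chi)$ by \S\ref{main proof}. We have $\chi'(r)=1$, and $[r]=1$ in $\Gamma_n$. Hence $\ord A(\chi)\ge p^n$ by \eqref{kida} and \eqref{finite level}.
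\end{proof}

\begin{proof}[Proof of bound \eqref{class number bound}]
For $n\ge1$, the analytic class number formula gives
\[
h_n^-/h_{n-1}^-=p\prod_{\theta,\psi}\big(-\tfrac12B_{1,\theta\psi}\big),
\]
where $\theta$ runs over the odd powers of $\omega$, and $\psi$ over the characters of $p$-power order and conductor $p^{n+1}$. All the factors are integral at $\ell$. So if $\ell$ divides the quotient, then some $B_{1,\theta\psi}$ vanishes modulo $\mathfrak L$.

The degree of $\Q(\theta,\zeta_p)$ is prime to $p$, and so $P=p^{v_p(\ell^{p-1}-1)}$. Theorem~\ref{washington theorem}, with $f=1$, now gives
\[
p^{n+1}\le2^{7p}P^2+2^{3p^2}P\le2^{3p^2}P^2\le p^{2p^2}P^2.
\]
Taking logarithms to the base $p$ yields \eqref{class number bound}.
\end{proof}

\end{document}
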